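\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\a{\mathfrak a}\def\b{\mathfrak b}\def\c{\mathfrak c}\def\g{\mathfrak g}
\def\h{\mathfrak h}\def\k{\mathfrak k}\def\p{\mathfrak p}\def\q{\mathfrak q}
\def\u{\mathfrak u}\def\gl{\mathfrak{gl}}
\def\cC{\mathcal C}\def\cN{\mathcal N}\def\cO{\mathcal O}
\def\rA{\mathrm A}\def\rB{\mathrm B}\def\rC{\mathrm C}\def\rD{\mathrm D}
\def\rE{\mathrm E}\def\rF{\mathrm F}\def\rG{\mathrm G}
\def\GL{\mathrm{GL}}\def\SO{\mathrm{SO}}\def\Sp{\mathrm{Sp}}
\def\mod{\operatorname{mod}}\def\rank{\operatorname{rank}}
\def\ssrank{\operatorname{ssrank}}\def\End{\operatorname{End}}
\def\Aut{\operatorname{Aut}}
\def\sub{\subseteq}\def\eps{\varepsilon}
\def\nodd{n_{\mathrm{odd}}}\def\nev{n_{\mathrm{ev}}}

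\title{On the dimension and irreducibility of commuting varieties of parabolic subalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Goddard and Goodwin characterized irreducibility of the commuting variety
$\cC(\p)$ of a parabolic subalgebra by modalities attached to all Levi
subgroups. For a Borel subalgebra $\b$ we evaluate these modalities in closed
form, and so determine $\dim\cC(\b)$ for every reductive group in pretty good
characteristic. In type $\rA$ it follows that the number of conjugacy classes
of the unitriangular group $U_n(q)$ has order of growth
$q^{\lfloor n(n+6)/12\rfloor}$ as $q\to\infty$. For arbitrary $\p$ we show that
only Levi subgroups of absolutely bounded rank need to be tested, and that the
single condition proposed by Goddard and Goodwin fails in every classical series.
\end{abstract}

\maketitle

\section{Introduction}

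Let $G$ be a connected reductive group over an algebraically closed field $k$,
whose characteristic $p$ is zero or pretty good for $G$. Fix a maximal torus, a
Borel subgroup and a parabolic subgroup $T\le B\le P$, and let $U$ be the
unipotent radical of $B$. Lie algebras are denoted by the corresponding Gothic
letters. We write $\cN(\p)$ for the nilpotent variety of $\p$ and
\[
\cC(\p)=\{(X,Y)\in\p\times\p\mid [X,Y]=0\}
\]
for its commuting variety. For a Levi subgroup $H\ge T$ of $G$ put
\[
\delta(P,H)=\mod(P\cap H:\cN(\p\cap\h))-\ssrank H,
\]
where $\mod$ is the modality and $\ssrank$ the semisimple rank.

The main theorem of Goddard and Goodwin \cite[Theorem 1.1]{GG} states that
$\cC(\p)$ is irreducible if and only if $\delta(P,H)<0$ for all $H\ne T$, and
that its dimension is then $\dim\p+\rank G$. This leaves open what the modalities
are, what the dimension is in the reducible case, and which $H$ have to be
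tested. Our first theorem settles the first two points for $P=B$.

\begin{theorem}\label{T:borel}
Suppose that the derived group of $G$ is simple of rank $l$, and define
$\mu(G)$ by the following table.
\[
\renewcommand{\arraystretch}{1.5}
\begin{array}{c|cccccccc}
G&\rA_l&\rB_l,\ \rC_l&\rD_l&\rG_2&\rF_4&\rE_6&\rE_7&\rE_8\\ \hline
\mu(G)&\big\lfloor\frac{l^2-4l+7}{12}\big\rfloor&
\big\lfloor\frac{l(l-1)}6\big\rfloor&\big\lfloor\frac{l(l-2)}6\big\rfloor&1&4&5&10&20
\end{array}
\]
\begin{itemize}
\item[(a)] $\mod(B:\u)=\mu(G)$.
\item[(b)] $\dim\cC(\b)=\dim\b+\rank G+\max\{0,\mu(G)-l\}$.
\item[(c)] $\mu(G)-\dim P/B\le\mod(P:\cN(\p))\le\mu(G)$ for every $P$.
\end{itemize}
\end{theorem}

General $G$ is handled by adding up over the simple components. The exceptional
values in (a) are not new: they were computed by Goodwin, Mosch and R\"ohrle,
see \cite{GMR,GMR2}. In the classical types exact values were known, from
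computer calculations, in rank at most $8$ \cite{GMR} and in type $\rA_l$ for
$l\le15$ \cite{PS}, see \cite[Section 7]{GG}. Lower bounds in all ranks are due
to R\"ohrle \cite{Ro}. Our contribution is the sharp upper bound in all ranks.
Its proof uses no computer, so it also reproves the classical part of the
classification of irreducible $\cC(\b)$ in \cite[Theorem 1.3]{GG}.

The next theorem concerns the third point, for every $P$. It is suggested in
\cite[Section 1]{GG} that for simple $G$ the one inequality $\delta(P,G)<0$
might suffice. In large rank the opposite is true: the small Levi subgroups
decide.

\begin{theorem}\label{T:para}
\begin{itemize}
\item[(a)] $\cC(\p)$ is irreducible if and only if $\delta(P,H)<0$ for all Levi
subgroups $H\ge T$ whose derived group is simple of rank at most $110000$.
\item[(b)] Every simple $G$ of classical type and rank at least $241$ has a
parabolic subgroup $P$ such that $\mod(P:\cN(\p))\le240<\ssrank G$ and $\cC(\p)$
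is reducible.
\end{itemize}
\end{theorem}

The point of (a) is that the bound does not depend on $G$, $P$ or $k$; we have
not tried to make it small. For maximal parabolic subgroups of $\GL_n(k)$ with
blocks $(a,b)$, irreducibility was known for $\min(a,b)\le5$ by Murray
\cite{Mu} and for $n\le16$ by \cite{GG}. Boos and Bulois \cite{BB} proved
reducibility for $(a,b)=(200,400)$. We improve both ends.

\begin{theorem}\label{T:max}
Let $P\le\GL_{a+b}(k)$ have two blocks, of sizes $a$ and $b$. Then $\cC(\p)$ is
irreducible if $\min(a,b)\le29$, and reducible if $\min(a,b)\ge110$.
\end{theorem}

Theorem \ref{T:borel} also applies to the number $k(U_n(q))$ of conjugacy classes
of the unitriangular group. Higman \cite{Hi} bounded it between
$q^{n^2/12+o(n^2)}$ and $q^{n^2/4+o(n^2)}$. The upper bound has been lowered by
Vera-L\'opez and Arregi and by Soffer, without closing the gap, see \cite{So}.
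The exponent $\nu(n)=\lfloor n(n+6)/12\rfloor$ occurs in a lower bound of
Vera-L\'opez and Arregi, and Lim conjectures that
$k(U_n(q))\sim K_nq^{\nu(n)}$ as $q\to\infty$ for an explicit constant $K_n$,
see \cite[Section 1]{Li}. We prove that this exponent is correct.

\begin{corollary}\label{C:higman}
For all $n\ge2$ and all prime powers $q$,
\[
q^{\nu(n)}\le k(U_n(q))\le 2^{\binom{n-1}2}q^{\nu(n)}.
\]
In particular, if $k(U_n(q))$ is a polynomial in $q$, then its degree is $\nu(n)$.
\end{corollary}

Each component of $\cC(\u)$ is symmetric in $X$ and $Y$. So for a general point
$(X,Y)$ of a component, the centralizer $\c_\u(X)$ lies in the closure of
$G\cdot X$. This use of symmetry goes back to Premet \cite{Pr}, and appears in
\cite{GR,LNS}. Our main step is a bound for linear spaces with this property,
proved in Section \ref{S:linear}. There we degenerate to a torus-stable
subspace, as Draisma, Kraft and Kuttler do in \cite{DKK}. The result is combined
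with a stratification by Jordan type, as in \cite{So}.

We end the introduction with what is not proved. We do not obtain a list of all
$P$ with $\cC(\p)$ irreducible, nor a formula for $\mod(P:\cN(\p))$ when
$P\ne B$. Corollary \ref{C:higman} determines neither the constant $K_n$ nor the
asymptotics in $n$ for fixed $q$.

\section{Modality and notation}\label{S:mod}

Let a connected algebraic group $K$ act on a variety $M$, and let $M_j$ be the
union of the orbits of dimension $j$. Then $\mod(K:M)=\max_j(\dim M_j-j)$. A
\emph{covering family} is a morphism $Y\to M$, from a possibly reducible variety,
whose image meets every orbit. The following lemma is standard; the argument
for (b) is Richardson's.

\begin{lemma}\label{L:mod}
\begin{itemize}
\item[(a)] $\mod(K:M)$ is the least dimension of a covering family.
\item[(b)] Let $M$ be closed and $K$-stable in a $K$-module $E$ with separable
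orbit maps. Let $K'\le K$ be a closed connected subgroup stabilizing a subspace
$E'$, and suppose that $(\k\cdot v)\cap E'=\k'\cdot v$ for all $v\in E'$. Then
$\mod(K':M\cap E')\le\mod(K:M)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $Y$ be a covering family and $Y_j$ the preimage of $M_j$. The surjection
$K\times Y_j\to M_j$ has fibres of dimension at least $\dim K-j$, so
$\dim M_j-j\le\dim Y$. Conversely, let $S\sub M_j$ be irreducible and $K$-stable.
By Rosenlicht's theorem some subvariety of dimension $\dim S-j$ meets all orbits
in a dense open $K$-stable subset of $S$. Noetherian induction finishes the proof.

(b) The tangent space to $K\cdot v\cap E'$ at $v$ lies in $\k'\cdot v$. So each
$K'$-orbit in this intersection is open in it, and there are finitely many.
Choose an irreducible $S\sub M_j\cap E'$ on which the $K'$-orbits have constant
dimension $j'$ and such that $\dim S-j'=\mod(K':M\cap E')$. Each $K$-orbit meets
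$S$ in dimension at most $j'$. So the fibres of $K\times S\to M_j$ have dimension
at most $\dim K-j+j'$, and $\dim M_j-j\ge\dim S-j'$.
\end{proof}

We use three further results from the literature. First, the adjoint orbit maps
of $P$ on $\p$ are separable \cite[Theorem 1.2]{GG}. Second, the stratification
in the proof of \cite[Theorem 1.1]{GG} gives
\begin{equation}\label{e:dim}
\dim\cC(\p)=\dim\p+\rank G+\max_{H\ge T}\delta(P,H),
\end{equation}
where $H=T$ is allowed. Third, $\mod(U:\u)=\mod(B:\u)+\ssrank G$ by
\cite[Theorem 5.1]{GMR}. Since $\dim\c_\u(X)\ge\dim C_U(X)$, projecting $\cC(\u)$
to its first factor now gives
\begin{equation}\label{e:BU}
\mod(B:\u)\le\dim\cC(\u)-\dim\u-\ssrank G.
\end{equation}

The number $\mod(P:\cN(\p))$ is additive over the simple components of $G$ and is
unchanged on passing to the adjoint group \cite[\S2.7]{Ja}. So in classical
type we may compute it in $\GL(V)$, or in $\SO(V)$ or $\Sp(V)$ with $p\ne2$.

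For a parabolic subgroup $Q\ge P$ we have
\begin{equation}\label{e:mono}
\mod(Q:\cN(\q))\le\mod(P:\cN(\p))\le\mod(Q:\cN(\q))+\dim Q/P.
\end{equation}
The first inequality follows from Lemma \ref{L:mod}(a), as
$\cN(\q)=Q\cdot\cN(\p)$. For the second, conjugate a covering family for $Q$ by a
set of representatives of $P\backslash Q$ given by local sections, and keep the
elements that lie in $\p$.

Finally, a cocharacter $\lambda$ of $T$ defines gradings $\g=\bigoplus\g(j)$ and
$\p=\bigoplus\p(j)$. Applying Lemma \ref{L:mod}(b) with $K'=C_P(\lambda)$ and
$E'=\p(2)$ gives
\begin{equation}\label{e:graded}
\mod(P:\cN(\p))\ge\dim\p(2)-\dim\p(0)+\dim Z(G).
\end{equation}

\section{Linear spaces in the centralizer of a nilpotent element}\label{S:linear}

In this section $G$ is $\GL(V)$, or it is $\SO(V)$ or $\Sp(V)$ and $p\ne2$. Let
$N=\dim V$, and let $X\in\g$ be nilpotent with $m_i$ Jordan blocks of size $i$.
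Let $\nodd$ and $\nev$ be the numbers of blocks of odd and of even size, and put
\[
d_i=\sum_{j\ge i}m_j,\qquad \Delta=\sum_im_i^2+\sum_im_im_{i+1}.
\]

\begin{proposition}\label{P:key}
Let $W$ be a linear subspace of $\c_\g(X)$ containing $X$. Suppose that
$\rank Y^j\le\rank X^j$ for all $Y\in W$ and $j\ge1$. Then the codimension of $W$
in $\c_\g(X)$ is at least
\[
\Gamma=\begin{cases}
\Delta&\text{if }G=\GL(V),\\
\frac12(\Delta-\nodd)&\text{if }G=\SO(V),\\
\frac12(\Delta-\nev+m_1)&\text{if }G=\Sp(V).
\end{cases}
\]
\end{proposition}

\begin{proof}
View $V$ as a $k[x]$-module, with $x$ acting as $X$. We shall decompose it into
Jordan blocks $J$ with generators $1_J$. For blocks $J,J'$ of sizes $\ell,\ell'$,
let $\phi_{J',J}:J\to J'$ be the module map with
$1_J\mapsto x^{\max(0,\ell'-\ell)}1_{J'}$, extended by zero on the other blocks.
Grade $V$ by $\deg x^i1_J=2i-\ell+1$. Then $x^i\phi_{J',J}$ has degree
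$2i+|\ell-\ell'|$.

\smallskip
\emph{The general linear group.}
Write $V=J_1\oplus\dots\oplus J_t$ and $\phi_{b,a}=\phi_{J_b,J_a}$. Let $S_0$ be
the torus that acts on each $J_a$ by an independent character $\eps_a$, and let
$S$ be the product of $S_0$ with the grading torus. We write weights of $S$ as
pairs (weight of $S_0$, degree).

The subspaces of dimension $\dim W$ that satisfy the hypotheses form a closed
$S$-stable subset of a Grassmannian. By Borel's fixed point theorem we may assume
that $W$ is $S$-stable. Its codimension is then the sum of its codimensions in the
weight spaces.

Call $Y\in\c_\g(X)$ \emph{forbidden} if $\rank(X+Y)^j>\rank X^j$ for some $j$.
Then $Y\notin W$, so the weights occurring in $Y$ contribute at least $1$ to the
codimension. We list contributions from pairwise disjoint sets of weights.
\begin{itemize}
\item[(i)] The elements of $W$ are nilpotent, so $W$ meets the Lie algebra of $S_0$
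trivially. The weight $(0,0)$ thus contributes at least $t$.
\item[(ii)] Let $a\ne b$, with $J_a$ and $J_b$ of equal size, and put
$Y=\phi_{b,a}+x\phi_{a,b}$. On $J_a\oplus J_b$ the map $Y$ is a single Jordan
block and $Y^2=X$. So $X+Y=Y+Y^2$ is also a single block there, and $Y$ is
forbidden. Its weights are among $(\gamma,0)$ and $(-\gamma,2)$, where
$\gamma=\eps_b-\eps_a$. Each such $\gamma$ contributes $1$.
\item[(iii)] If the sizes of $J_a$ and $J_b$ differ by $1$, then
$Y=\phi_{b,a}+\phi_{a,b}$ is forbidden for the same reason. Its weights are
$(\pm\gamma,1)$, and each such pair $\pm\gamma$ contributes $1$.
\end{itemize}
The total is $\sum m_i+\sum m_i(m_i-1)+\sum m_im_{i+1}=\Delta$.

\smallskip
\emph{The orthogonal and symplectic groups.}
Let $*$ denote the adjoint with respect to the form. Call a size $\ell$
\emph{symmetric} if it is odd and $G=\SO(V)$, or even and $G=\Sp(V)$. Call it
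\emph{alternating} otherwise. Write $m_i=2t_i+\kappa_i$ with $\kappa_i\in\{0,1\}$.
By the classification of nilpotent orbits \cite[Chapter 1]{Ja}, $\kappa_i=0$ for
alternating $i$, and there is an orthogonal decomposition
\[
V=\bigoplus_{a=1}^t(J_a\oplus J_{-a})\oplus\bigoplus_{\kappa_i=1}K_i .
\]
Here $J_{\pm a}$ are totally isotropic blocks dual to each other, and $K_i$ is a
nondegenerate block of size $i$. Generators can be chosen so that, for dual blocks
$J,\bar J$ of size $\ell$, the pairing of $x^i1_J$ with $x^j1_{\bar J}$ is $\pm1$
if $i+j=\ell-1$ and is zero otherwise. Comparing signs, we find that
$x^i\phi_{a,-a}\in\g$ when $J_a$ has alternating size and $i$ is even, and when
$J_a$ has symmetric size and $i$ is odd.

Now let $S_0$ act on $J_a$ by $\eps_a$, where $\eps_{-a}=-\eps_a$, and trivially
on the $K_i$. As before we may assume that $W$ is $S$-stable. Item (i)
contributes $t=\sum t_i$. Items (ii) and (iii) apply to signed indices
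$b\ne\pm a$, with $Y-Y^*$ in place of $Y$. They contribute
$\sum2t_i(t_i-1)$ and $\sum2t_it_{i+1}$. There are three more contributions. In
each, $\ell$ is the size of $J_a$.
\begin{itemize}
\item[(iv)] Let $\ell$ be alternating and $Y=\phi_{a,-a}+x^2\phi_{-a,a}$. On
$J_a\oplus J_{-a}$ we have $Y^2=X^2$ and $X^\ell=0$, so
$(X+Y)^\ell=2^{\ell-1}x^{\ell-1}\phi_{a,-a}\ne0$. Thus $Y$ is forbidden. Its
weights are among $(2\eps_a,0)$ and $(-2\eps_a,4)$. Using both signs of $a$, we
get $2t_\ell$ for each alternating $\ell$.
\item[(v)] Let $\kappa_\ell=1$, $\phi=\phi_{K_\ell,J_{-a}}$ and
$Y=\phi-\phi^*+x\phi_{-a,a}$. On $J_{-a}\oplus K_\ell\oplus J_a$ the map $Y$ is a
single block and $Y^3$ is a nonzero scalar times $X$. So $X+Y$ is a single block
there, and $Y$ is forbidden. Its weights are among $(\eps_a,0)$ and
$(-2\eps_a,2)$. We get $2t_\ell\kappa_\ell$ for each symmetric $\ell$.
\item[(vi)] Let $A$ be the set of $a>0$ with $\kappa_{\ell-1}=1$ or
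$\kappa_{\ell+1}=1$, where $\kappa_0=0$. We claim that the weights $(\eps_a,1)$,
$a\in A$, and $(0,2)$ together contribute at least $|A|$.
\end{itemize}

To prove (vi), choose for each $a\in A$ a block $K=K_{\ell\pm1}$, and put
$Y_a=\phi-\phi^*$ with $\phi=\phi_{K,J_{-a}}$. This has weight $(\eps_a,1)$. Let
$X_a\in\c_\g(X)$ be equal to $X$ on $J_a\oplus J_{-a}$ and zero on the other
blocks. It lies in the weight space $(0,2)$. Put $A'=\{a\in A\mid Y_a\in W\}$.
It suffices to show that the $X_a$, $a\in A'$, are linearly independent modulo $W$.

Suppose that $\sum_{a\in A'}c_aX_a\in W$ with $c_b\ne0$. Then
$X'=X+s\sum c_aX_a+Y_b$ lies in $W$ for all $s\in k$. Take $s$ general, and let
$\ell$ and $K$ belong to $b$. Off $V'=J_{-b}\oplus K\oplus J_b$, the maps $X'$ and
$X$ have the same Jordan type. On $J_{\pm b}$ the map $X'-Y_b$ acts as $\alpha x$,
where $\alpha=1+sc_b$ is general. Rescale $1_{J_b}$ so that $Y_b$ restricts to
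$\phi_{J_b,K}$ on $K$, and put
\[
f=\sum_{i=0}^{\ell-1}\alpha^i,\qquad g=\sum_{i=0}^{\ell-2}(i+1)\alpha^i .
\]
If $K$ has size $\ell-1$, then $X'^\ell1_{J_{-b}}=g\,x^{\ell-1}1_{J_b}\ne0$,
whereas $X^\ell$ vanishes on $V'$. If $K$ has size $\ell+1$, then
\[
X'^\ell1_{J_{-b}}=f\,x^\ell1_K+g\,x^{\ell-1}1_{J_b},\qquad
X'^\ell1_K=x^\ell1_K+f\,x^{\ell-1}1_{J_b}.
\]
The determinant $f^2-g$ is a monic polynomial in $\alpha$. So $X'^\ell$ has rank
at least $2$ on $V'$, whereas $X^\ell$ has rank $1$. Both cases contradict the
hypothesis on $W$, and (vi) follows.

It remains to add up. For each size $i$, items (i), (ii), (iv) and (v) give
$\frac12(m_i^2+m_i)$ if $i$ is alternating and $\frac12(m_i^2-m_i)$ if $i$ is
symmetric. Items (iii) and (vi) give
\[
\tfrac12\sum_im_im_{i+1}-\sum_{i\text{ alternating}}t_i\kappa_{i-1}\kappa_{i+1}.
\]
Since $t_i\kappa_{i-1}\kappa_{i+1}$ is at most $m_i/2$, and is zero for $i=1$,
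the total is at least $\Gamma$.
\end{proof}

\section{On the dimension of $\cC(\b)$}\label{S:borel}

We keep the notation of Section \ref{S:linear}. By \cite[\S3.1--3.2]{Ja}, the
dimension $z$ of $\c_\g(X)$ is $\sum d_i^2$, $\frac12(\sum d_i^2-\nodd)$ or
$\frac12(\sum d_i^2+\nodd)$ for $\GL(V)$, $\SO(V)$ or $\Sp(V)$ respectively, and
$\dim G\cdot X=\dim\g-z$.

\begin{proposition}\label{P:upper}
For each irreducible component $Z$ of $\cC(\u)$ there is a nilpotent $X\in\g$ with
$\dim Z\le\frac12(\dim\g+z)-\Gamma$.
\end{proposition}

\begin{proof}
The connected group $\GL_2(k)$ acts on $\cC(\u)$ by taking linear combinations of
the two entries. So $Z$ is stable under $(X,Y)\mapsto(Y,X)$. There are finitely
many nilpotent orbits, so there is one, $\cO$, such that the points of $Z$ with
first entry in $\cO$ are dense. By symmetry
$Z\sub\overline\cO\times\overline\cO$.

Let $Z^\circ$ be the dense set of $(X,Y)\in Z$ that have $X\in\cO$ and lie on no
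other component. For such a point, the irreducible set $\{X\}\times\c_\u(X)$ lies
in some component, and this must be $Z$. Hence $\c_\u(X)\sub\overline\cO$, and
Proposition \ref{P:key} gives $\dim\c_\u(X)\le z-\Gamma$. By the theorem of
Spaltenstein and Steinberg \cite[Chapter 10]{Ja},
$\dim(\cO\cap\u)=\frac12\dim\cO=\frac12(\dim\g-z)$. Projecting $Z^\circ$ to its
first factor gives the result.
\end{proof}

To maximize this bound we put
\[
\Theta=\tfrac12\sum d_i^2-\Delta,\qquad
u=m_1-m_5,\quad v=m_2-m_4,\quad w=m_3-m_1-m_5 .
\]

\begin{lemma}\label{L:square}
We have $N^2-12\Theta\ge3w^2+4(u^2+uv+v^2)$, with equality if all blocks have
size at most $5$.
\end{lemma}

\begin{proof}
Since $N=\sum im_i$ and $\sum d_i^2=\sum_{i,j}\min(i,j)m_im_j$, the left side is
$\sum_{i,j}c_{ij}m_im_j$ with
\[
c_{ij}=\min(i,j)\,(\max(i,j)-6)+12\delta_{i,j}+6\delta_{|i-j|,1}.
\]
We have $c_{ij}\ge0$ if $\max(i,j)\ge6$. The remaining entries form the matrix
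\[
\begin{pmatrix}
7&2&-3&-2&-1\\2&4&0&-4&-2\\-3&0&3&0&-3\\-2&-4&0&4&2\\-1&-2&-3&2&7
\end{pmatrix},
\]
which is the matrix of the right side.
\end{proof}

Because $u$ and $v$ are integers, we also have
\begin{equation}\label{e:uv}
4(u^2+uv+v^2)-4u+1=(2u+v-1)^2+v(3v+2)\ge0,
\end{equation}
and likewise with $u$ and $v$ exchanged.

\begin{proof}[Proof of Theorem \ref{T:borel}]
(a) For the exceptional types see \cite{GMR,GMR2}. Let $G$ be as in Section
\ref{S:linear}.

\emph{Upper bounds.} For $\GL(V)$, Proposition \ref{P:upper} and Lemma
\ref{L:square} give
\begin{equation}\label{e:GL}
\dim\cC(\u)-\dim\u\le\max\,(\Theta+N/2)\le N(N+6)/12 .
\end{equation}
By \eqref{e:BU}, $\mod(B:\u)\le\nu(N)-(N-1)=\mu(G)$.

For the other groups, \eqref{e:BU} and Proposition \ref{P:upper} show that
$\mod(B:\u)\le\frac12(z-l)-\Gamma$ for some $X$. For $\SO(V)$ this reads
\[
24\,(\mod(B:\u)+l/2)\le12\Theta+6\nodd .
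\]
Comparing coefficients of each $m_i$ shows that $2N-6\nodd\ge-4u$. So by Lemma
\ref{L:square} and \eqref{e:uv} the right side is at most $(N+1)^2$. For
$\Sp(V)$ it reads
\[
24\,(\mod(B:\u)+l/2)\le12\Theta+6\nodd+12\nev-12m_1 .
\]
Here $4N-6\nodd-12\nev+12m_1\ge-4v$, so the right side is at most $(N+2)^2$.

Thus $\mod(B:\u)\le(l^2-l+1)/6$ in types $\rB_l$ and $\rC_l$, and
$\mod(B:\u)\le l(l-2)/6+1/24$ in type $\rD_l$. As $l^2-l+1$ is odd, the integer
part of the bound is $\mu(G)$ in each case.

\emph{Lower bounds.} These are of the kind found in \cite{Hi,Ro}. Given the $m_i$,
let $(e_j)$ be the sequence $(\dots,d_4,d_2,d_1,d_3,d_5,\dots)$. Then
$\sum_j(e_j-e_{j+1})^2=m_1^2+\sum_i(m_i+m_{i+1})^2=2\Delta$, so
\[
\Theta=\sum_je_je_{j+1}-\tfrac12\sum_je_j^2 .
\]
In each case below we take a dominant cocharacter whose weight spaces on $V$ have
dimensions $e_j$, consecutive weights differing by $2$. We apply \eqref{e:graded}
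with $\b(2)=\g(2)$ and $\dim\b(0)=\frac12(\dim\g(0)+\rank G)$. The resulting
bound is an integer.

For $\GL(V)$ the bound is $\Theta+N/2-(N-1)$. Write $N=6t+s$ with $0\le s\le5$,
and take $t$ blocks of size $4$, $t$ blocks of size $2$ and, if $s>0$, one further
block of size $s$. Lemma \ref{L:square} gives $N^2-12\Theta\le7$. Hence
$\Theta+N/2=\nu(N)$, and the bound is $\mu(G)$.

For $\Sp(V)$ take $e=(a,b,b,a)$ with $a=\lfloor l/3\rfloor$ and $b=l-a$. The
bound is
\[
ab-\binom{a+1}2=\frac{l(l-1)-(l-3a)(l-3a-1)}6=\mu(G).
\]

For $\SO(V)$, with $N\ge5$, choose $u\in\{0,1,2\}$ and $w\in\{-1,0,1,2\}$ such
that $4u+3w\equiv N\pmod{12}$. Put $m_5=(N-4u-3w)/12$, $m_1=m_5+u$ and
$m_3=2m_5+u+w$, and let the other $m_i$ vanish. These numbers are nonnegative,
and $e$ has the form $(a,b,c,b,a)$ with $c=\nodd$. We have $\dim\g(2)=ab+bc$ and
$\dim\g(0)=a^2+b^2+\binom c2$. So the bound is
\[
\frac\Theta2+\frac c4-\frac l2=\frac{(N+1)^2-3w^2-(2u-1)^2}{24}-\frac l2 .
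\]
Since $3w^2+(2u-1)^2\le21$, this is $\lfloor(N+1)^2/24-l/2\rfloor=\mu(G)$.

(b) By \eqref{e:dim} and $\delta(B,T)=0$, we must show that
$\delta(B,H)\le\max\{0,\delta(B,G)\}$ for all $H$. The left side is a sum over the
simple components of $H$, and we may discard the terms that are not positive. If
$G$ is exceptional and $H\ne G$, the only possible positive term comes from
$\rE_7\le\rE_8$, and $3\le12$.

Give the types $\rA_{n-1}$, $\rB_n$, $\rC_n$, $\rD_n$ the size $n$. By (a), a
component of size $n$ contributes $\lfloor n\psi(n)\rfloor$, where
\[
\psi_\rA(n)=\frac{n-18+24/n}{12},\qquad
\psi_\rB(n)=\psi_\rC(n)=\frac{n-7}6,\qquad\psi_\rD(n)=\frac{n-8}6 .
\]
For $n\ge5$ these functions increase and $\psi_\rA\le\psi_\rD\le\psi_\rB$. Let $G$
have size $n$ and function $\psi$. The components of $H$ with positive
contribution have sizes $n_i\ge8$ with $\sum n_i\le n$, and have type $\rA$ or the
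type of $G$. If there are any, then $\psi(n)>0$ and they contribute at most
$\sum n_i\psi(n)\le n\psi(n)$ in total. Taking integer parts proves (b).

(c) This follows from (a) and \eqref{e:mono}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:higman}]
Take $G=\GL_n(\overline{\mathbb F}_q)$. The matrices $1+X$ and $1+Y$ commute exactly
when $X$ and $Y$ do, so $k(U_n(q))=|\cC(\u)(\mathbb F_q)|/q^{\dim\u}$. The variety
$\cC(\u)$ is cut out by $\binom{n-1}2$ quadrics. By B\'ezout's inequality the
degrees of its components sum to at most $2^{\binom{n-1}2}$. An affine variety of
dimension $d$ and degree $D$ has at most $Dq^d$ points over $\mathbb F_q$
\cite{LR}. So the upper bound follows from \eqref{e:GL}.

For the lower bound use the grading in the proof above, and let
$\a=\bigoplus_{j\ge2}\g(j)$. As $[\a,\a]\sub\bigoplus_{j\ge4}\g(j)$, each element of
$\a$ has a centralizer in $\a$ of dimension at least $\dim\g(2)$. Finally
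$\dim\a+\dim\g(2)-\dim\u=\Theta+n/2=\nu(n)$.
\end{proof}

\section{On irreducibility of $\cC(\p)$}\label{S:para}

Let $P\le\GL(V)$ be the stabilizer of a flag. The $P$-orbits in $\cN(\p)$
correspond to isomorphism classes of pairs consisting of a nilpotent operator and
a stable flag of the given type. Since $\GL(V)\to\GL(V)/P$ has local sections, a
$d$-dimensional algebraic family of pairs that contains every isomorphism class
yields a covering family of dimension $d$.

The first lemma shows that one large block does not raise the modality. For a
single invariant subspace, the bound on the number of Jordan blocks in its proof
is in the spirit of Ringel and Schmeier \cite{RS}.

\begin{lemma}\label{L:bounded}
\begin{itemize}
\item[(a)] Let $P\le\GL(V)$ be the stabilizer of a flag with consecutive members
$V_-\sub V_+$, and put $r=\dim V_-+\dim V/V_+$. Then $\mod(P:\cN(\p))\le r(r-1)$.
\item[(b)] Let $P$ be the stabilizer in $\SO(V)$ or $\Sp(V)$ of an isotropic flag
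whose largest member has dimension $s$. Then $\mod(P:\cN(\p))\le2s(2s-1)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Call $X\in\cN(\p)$ \emph{reduced} if there is no $X$-stable decomposition
$V=J\oplus V'$ with $0\ne J\sub V_+$ and $V_-\sub V'$. Given such a decomposition,
the flag is determined by its intersection with $V'$, which has the same value of
$r$, and there are finitely many Jordan types for $J$. By induction on $\dim V$ it
suffices to find a family of dimension at most $r(r-1)$ covering the reduced
elements.

Let $X$ be reduced, with $m_j$ blocks of size $j$. Let $R_j\sub V$ and
$R_j'\sub V^*$ be the kernels of $X^j$ and of its transpose. The pairing
$\langle y,f\rangle=f(X^{j-1}y)$ on $R_j\times R_j'$ has rank $m_j$, and it vanishes
when $y\in R_{j-1}$ or $f\in R_{j-1}'$. It also vanishes on
$(R_j\cap V_+)\times(R_j'\cap V_-^\perp)$. Otherwise $J=k[X]y$ and
$V'=\bigcap_i\ker(fX^i)$ would give a decomposition as above. Hence
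\[
m_j\le\dim\frac{R_j+V_+}{R_{j-1}+V_+}+\dim\frac{R_j'+V_-^\perp}{R_{j-1}'+V_-^\perp}.
\]
Summing over $j$ shows that $X$ has at most $r$ Jordan blocks. The same is then
true on every subquotient of $V$.

Now fix $X$ in one of these finitely many Jordan forms. Each $X$-stable flag of
our type refines to a stable flag that is complete below $V_-$ and above $V_+$.
Such a flag is built in $r$ steps, each choosing a stable line or hyperplane in a
subquotient. Each step has at most $r-1$ parameters, and (a) follows.

(b) Let $\bar P\le\GL(V)$ stabilize the members of the flag and their perpendicular
spaces. Then $\p$ is the fixed space of the involution $Y\mapsto-Y^*$ of $\bar\p$.
So $[\bar\p,X]\cap\p=[\p,X]$ for $X\in\p$. Apply Lemma \ref{L:mod}(b) and part (a)
with $r=2s$.
\end{proof}

Next we show that two large blocks do raise the modality. Graded families were
used for this purpose in \cite{BB}.

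\begin{lemma}\label{L:witness}
We have $\delta(P,G)\ge0$ in the following cases:
\begin{itemize}
\item[(a)] $G=\GL_{220}(k)$ and $P$ stabilizes a subspace of dimension $110$;
\item[(b)] $G=\SO(V)$ or $\Sp(V)$ has rank $165$ and $P$ stabilizes a maximal
isotropic subspace.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{e:mono} we may take $P$ to be the full stabilizer of the subspace $E$.
For a graded space $M$ put $\chi(M)=\dim M(2)-\dim M(0)$. If $\dim E=55t$, grade
$E$ with dimensions
\[
t\cdot(1,7,13,14,10,6,3,1)\quad\text{in degrees}\quad-3,-1,1,3,5,7,9,11 .
\]
Then $\chi(\gl(E))=(501-561)t^2=-60t^2$ and
$\chi(E\otimes E)=(385-210)t^2=175t^2$. For the symmetric and exterior squares of
$E$ we get $\frac12(175t^2+13t)$ and $\frac12(175t^2-13t)$.

In (a) take $t=2$ and grade $V$ as $E\oplus E^*$. Then
$\p\cong\gl(E)\oplus\gl(E^*)\oplus(E\otimes E)$, so $\chi(\p)=220\ge219$.

In (b) take $t=3$. Now $\p$ is the sum of $\gl(E)$, the symmetric or exterior
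square of $E$ and, in type $\rB$, a copy of $E$. As $\chi(E)=0$, we get
$\chi(\p)\ge\frac12(55\cdot9-39)=228\ge165$. Both cases now follow from
\eqref{e:graded}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:para}]
(a) The condition is necessary by \cite[Theorem 1.1]{GG}. Suppose that $\cC(\p)$ is
reducible. By the same theorem and additivity, $\delta(P,H)\ge0$ for some $H$ with
simple derived group. Assume that $\ssrank H>110000$. Then $H$ has classical type
and $\mod(P\cap H:\cN(\p\cap\h))>110000$. We describe $P\cap H$ by a flag in the
natural module and find a small Levi subgroup $H'$ with $T\le H'\le H$ and
$\delta(P,H')\ge0$.

Let $H$ have type $\rA$. By Lemma \ref{L:bounded}(a), $r>218$ for every pair of
consecutive members of the flag. So the first member of dimension at least $110$
also has codimension at least $110$. Choose $110$ weight vectors inside it and
$110$ outside it. They determine $H'$ of type $\rA_{219}$, and Lemma
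\ref{L:witness}(a) applies to $P\cap H'$.

In the other types Lemma \ref{L:bounded}(b) gives $s\ge165$. Choose $165$ weight
vectors in the largest member of the flag. Together with their duals, and the zero
weight space in type $\rB$, they determine $H'$ of type $\rB_{165}$, $\rC_{165}$ or
$\rD_{165}$. Lemma \ref{L:witness}(b) applies to $P\cap H'$.

(b) In type $\rA$, let $P$ be the stabilizer of a complete flag in a subspace of
dimension $16$. In the other types use a complete flag in an isotropic subspace of
dimension $8$. Lemma \ref{L:bounded} gives $\mod(P:\cN(\p))\le16\cdot15=240$. There
is a Levi subgroup $H\ge T$ of type $\rA_{16}$, $\rB_8$, $\rC_8$ or $\rD_8$,
respectively, in which $P\cap H$ is a Borel subgroup. The corresponding values of
$\mu(H)$ are $16$, $9$, $9$ and $8$. So $\delta(P,H)\ge0$, and $\cC(\p)$ is
reducible.
\end{proof}

For maximal parabolic subgroups there is a sharper form of Lemma
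\ref{L:bounded}(a). It is a geometric counterpart of a counting formula of Evseev
\cite[Theorem 1.1]{Ev}. That formula and the example in \cite{BB} could also be
used to obtain counterexamples as in Theorem \ref{T:para}(b) in type $\rA$. Our
proof uses heights, as in Kaplansky's proof of Ulm's theorem.

\begin{lemma}\label{L:height}
Let $P\le\GL(V)$ be the stabilizer of a subspace $E$ of dimension $a\ge1$. Then
$\mod(P:\cN(\p))\le\nu(a)-a+1$.
\end{lemma}

\begin{proof}
Fix a nilpotent $k[x]$-module structure on $V$ and a descending chain $(F_j)$ of
subspaces of $E$, with stabilizer $Q\le\GL(E)$. Up to isomorphism there are
finitely many relevant choices. Let $I$ be the variety of linear embeddings
$\iota:E\to V$ whose image is a submodule and which satisfy
$\iota^{-1}(x^jV)=F_j$ for all $j$. The map $\pi:I\to\cN(\q)$,
$\iota\mapsto\iota^{-1}x\iota$, is $Q$-equivariant.

We claim that each nonempty fibre of $\pi$ is one orbit of the group $\Aut(V)$ of
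module automorphisms. Let $\pi(\iota)=\pi(\iota')$, and consider the component
$\iota(E)\to k[x]/(x^\ell)$ of the module map $\iota'\iota^{-1}$ in a Jordan block
of $V$. It kills $\iota(E)\cap x^\ell V$, so it is defined on a submodule of
$V/x^\ell V$. As $k[x]/(x^\ell)$ is self-injective, it extends to $V$. Hence
$\iota'\in\End(V)\iota$, where $\End(V)$ is the algebra of module endomorphisms.
By symmetry $\End(V)\iota=\End(V)\iota'$. The orbits $\Aut(V)\iota$ and
$\Aut(V)\iota'$ are both dense in this vector space, so they coincide.

It follows that the isomorphism class of the pair $(V,\iota(E))$ depends only on
the $Q$-orbit of $\pi(\iota)$. By Theorem \ref{T:borel}(c), or trivially if $a=1$,
there is a covering family $Y\to\cN(\q)$ with $\dim Y\le\nu(a)-a+1$. Choose a finite
union of subvarieties of $Y\times_{\cN(\q)}I$, of dimension at most $\dim Y$, that
has the same image in $Y$ as the whole fibre product. The resulting pairs
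$(V,\iota(E))$, over our finitely many choices, represent all $P$-orbits in
$\cN(\p)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:max}]
If $\min(a,b)\ge110$, then Lemma \ref{L:witness}(a) applies to a Levi subgroup of
type $\rA_{219}$, and $\cC(\p)$ is reducible.

Let $\min(a,b)\le29$, and let $H\ge T$ be a Levi subgroup with simple derived
group. If $H\le P$, then the modality is zero and $\delta(P,H)<0$. Otherwise
$P\cap H$ is maximal parabolic in $H$, and its smaller block has size
$1\le c\le29$. Transposition exchanges the two blocks, so Lemma \ref{L:height}
applies with $c$ in place of $a$. Since $\ssrank H\ge2c-1$, we get
\[
\delta(P,H)\le\nu(c)-3c+2\le\frac{c^2-30c+24}{12}<0 .
\]
Thus $\cC(\p)$ is irreducible by Theorem \ref{T:para}(a).
\end{proof}

\end{document}
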